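\documentclass{elsarticle}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Tr}{{\rm Tr}}

\begin{document}

\title{Which Riesz operators are compact plus quasi-nilpotent?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} West proved in 1966 that a Riesz operator on a Hilbert space is the sum of a compact operator and a quasi-nilpotent one. We show that this fails on Banach spaces, which settles the West decomposition problem. The obstruction is a singular spectral trace. We construct a separable Banach space and an operator $T$ with compact square such that, for every compact $K,$ the squares of the first $n$ eigenvalues of $T+K$ add up to $(1+o(1))\log n.$ We also determine the exact rate of decay of the eigenvalues which guarantees a West decomposition on every Banach space: it is square summability.
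\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex Banach space and let $\mathcal{L}(X)$ denote its algebra of bounded operators. An operator $T\in\mathcal{L}(X)$ is called a Riesz operator if $T-\zeta$ is Fredholm for every $\zeta\neq0.$ Its non-zero spectrum consists of isolated eigenvalues of finite multiplicity. Thus $T$ has an eigenvalue sequence\footnote{We list the non-zero eigenvalues with algebraic multiplicities in order of non-increasing modulus, and complete a finite list by zeros. The order among eigenvalues of equal modulus is immaterial.} $\lambda(T)=\{\lambda(n,T)\}_{n\geq0},$ and $T$ is quasi-nilpotent exactly when $\lambda(T)=0.$

On the Hilbert space $H=l_2,$ Ringrose \cite{Ringrose} split every compact operator into a normal operator with the same eigenvalues and a quasi-nilpotent remainder. This splitting is what makes it possible to compute traces from eigenvalues. Sukochev and Zanin \cite{SZ}, extending the work of Kalton \cite{Kalton1998}, used it to prove the Lidskii formula for every trace on an ideal closed with respect to the logarithmic submajorization. For Riesz operators, the splitting is due to West \cite{West}.

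\begin{thm}\label{west theorem} Every Riesz operator on $H$ is the sum of a compact operator and a quasi-nilpotent operator.
\end{thm}

Such a sum is called a West decomposition. On any Banach space, an operator with a West decomposition is a Riesz operator. The converse is known as the West decomposition problem. It goes back to \cite{West}; see also \cite{BMSW,DH}.

\begin{quest}\label{west question} Does every Riesz operator on a Banach space have a West decomposition?
\end{quest}

There are positive answers of two kinds. The first kind restricts the space. Davidson and Herrero \cite{DH} treated $c_0$ and $l_p,$ $1\leq p<\infty,$ and Zhong \cite{Zhong} treated $B$-convex spaces. The second kind restricts the eigenvalues. Laurie and Radjavi \cite{LR} obtained the decomposition on an arbitrary space when $\sum_nn|\lambda(n,T)|<\infty.$ As in \cite{SZ}, we regard a bounded sequence as a diagonal operator on $H.$ Conditions of the second kind are then expressed by ideals in $\mathcal{L}(H).$

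\begin{quest}\label{ideal question} For which ideals $\mathcal{I}$ in $\mathcal{L}(H)$ does every Riesz operator $T$ with $\lambda(T)\in\mathcal{I},$ on every Banach space, have a West decomposition?
\end{quest}

We answer Question \ref{west question} in the negative by exhibiting eigenvalue asymptotics which no compact perturbation can change.

\begin{thm}\label{main theorem} Let $\rho\notin l_2$ be a non-increasing sequence with $0<\rho(n)\leq(n+1)^{-1/2},$ $n\geq0.$ There exist a separable Banach space $X$ and an operator $T\in\mathcal{L}(X)$ with the following properties.
\begin{enumerate}[(a)]
\item\label{maina} The operator $T^2$ is compact, so that $T$ is a Riesz operator, and $\lambda(T)=\rho.$
\item\label{mainb} For every compact operator $K\in\mathcal{L}(X),$
$$\lim_{n\to\infty}\frac{\sum_{k=0}^n\lambda(k,T+K)^2}{\sum_{k=0}^n\rho(k)^2}=1.$$
\end{enumerate}
In particular, every compact perturbation of $T$ has infinite spectrum, and $T$ has no West decomposition.
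\end{thm}

For $\rho(n)=(n+1)^{-1/2},$ part \eqref{mainb} says that the Dixmier trace of $(T+K)^2,$ computed from the eigenvalues, equals $1$ whatever $K$ is.

Two other lifting theorems for Hilbert space operators fail for the same reason. Olsen \cite{Olsen} proved that if $p$ is a polynomial and $p(T)$ is compact, then $p(T+K)=0$ for some compact $K.$ Stampfli \cite{Stampfli} proved that the Weyl spectrum of $T$ (the intersection of the spectra of all compact perturbations of $T$) is the spectrum of a single compact perturbation. The Weyl spectrum of the operator in Theorem \ref{main theorem} is $\{0\}.$

\begin{cor} Neither Olsen's theorem (even for $p(z)=z^2$) nor Stampfli's theorem extends to separable Banach spaces.
\end{cor}

The condition $\rho\notin l_2$ cannot be weakened. This leads to a complete answer to Question \ref{ideal question}, in which $\mathcal{L}_2$ denotes the Hilbert-Schmidt ideal.

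\begin{thm}\label{threshold theorem} Let $\mathcal{I}$ be an ideal in $\mathcal{L}(H).$
\begin{enumerate}[(a)]
\item\label{thra} If $\mathcal{I}\subset\mathcal{L}_2,$ then every Riesz operator $T$ on a Banach space with $\lambda(T)\in\mathcal{I}$ has a West decomposition.
\item\label{thrb} If $\mathcal{I}\not\subset\mathcal{L}_2,$ then some Riesz operator $T$ on a separable Banach space has $\lambda(T)\in\mathcal{I}$ and no West decomposition.
\end{enumerate}
\end{thm}

The operator in Theorem \ref{main theorem} has the form $T=BA,$ where $A:X\to H,$ $B:H\to X$ and $AB=\rho.$ We build $X$ so that no composition $H\to X\to H$ is essentially larger than $\rho,$ and so that every compact operator on $X$ factors through $H$ with compact factors (Theorem \ref{space theorem}). A compact perturbation of $T$ then has the same eigenvalues as a Hilbert space operator which differs from $\rho$ by a lower order term. The Lidskii formula of \cite{SZ} finishes the proof. Singular spectral traces on Banach space operator ideals have recently been constructed in \cite{APRS,NPS}; here we need traces on $H$ only.

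Several ingredients of the construction are classical. We enlarge a space by successive push-outs, as Pisier \cite{Pisier1983} did following Kislyakov. Pisier's estimates concern norm limits of finite rank operators, whereas Question \ref{west question} requires control of all compact operators. To reach those, we compare normalised traces along an infinite chain, an idea of Enflo \cite{Enflo} and Davie \cite{Davie}. Such a chain tolerates only summable losses. The estimate which makes the two methods compatible is the asymptotically sharp matrix completion in Theorem \ref{completion theorem}.

\section{Preliminaries}

\subsection{Eigenvalues and singular values}

We write $\mu(R)=\{\mu(n,R)\}_{n\geq0}$ for the singular values of an operator $R$ between Hilbert spaces and $\|R\|_2$ for its Hilbert-Schmidt norm. We also use the norms
$$\|R\|_{(n)}=\Big(\sum_{k=0}^n\mu(k,R)^2\Big)^{1/2}=\sup\|qRp\|_2,\quad n\geq0,$$
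where $p$ and $q$ run over the orthogonal projections of rank at most $n+1.$ Horn's inequality and the Cauchy-Schwarz inequality give
\begin{equation}\label{horn}
\sum_{k=0}^n\mu(k,R_1R_2)\leq\|R_1\|_{(n)}\|R_2\|_{(n)}.
\end{equation}

Let $V:X\to Y$ and $W:Y\to X$ be bounded operators. For $\zeta\neq0$ and $m\geq1,$ the operator $V$ maps $\ker(WV-\zeta)^m$ bijectively onto $\ker(VW-\zeta)^m.$ Hence, if both products are Riesz operators, then
\begin{equation}\label{related}
\lambda(WV)=\lambda(VW).
\end{equation}

\subsection{Spectral traces}

A trace on an ideal $\mathcal{I}$ in $\mathcal{L}(H)$ is a unitarily invariant linear functional on $\mathcal{I}.$ We write $R'\prec\prec_{\log}R$ if $\prod_{k=0}^n\mu(k,R')\leq\prod_{k=0}^n\mu(k,R)$ for all $n.$ This implies the same inequalities with sums in place of products. By Weyl's inequality, $\lambda(R)\prec\prec_{\log}R$ for compact $R.$ An ideal is closed with respect to the logarithmic submajorization if it contains, along with $R,$ every $R'\prec\prec_{\log}R.$ We use Theorem 8(a) of \cite{SZ}.

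\begin{thm}\label{sz theorem} Let $\varphi$ be a trace on an ideal $\mathcal{I}$ of compact operators which is closed with respect to the logarithmic submajorization. Then $\varphi(R)=\varphi(\lambda(R))$ for every $R\in\mathcal{I}.$
\end{thm}

\subsection{Factorization through Hilbert space}

The next criterion is due to Lindenstrauss and Pe\l czy\'nski (see Theorem 2.4 in \cite{PisierCBMS}).

\begin{thm}\label{lp criterion} Let $K\in\mathcal{L}(X)$ and $c\geq0.$ Suppose that
$$\sum_{i=1}^n\Big\|\sum_{j=1}^nu_{ij}Kz_j\Big\|^2\leq c^2\sum_{j=1}^n\|z_j\|^2$$
for all $n,$ all $z_1,\dots,z_n\in X$ and all unitary matrices $(u_{ij}).$ Then there are a Hilbert space $\mathcal{H}$ and operators $f:X\to\mathcal{H},$ $x:\mathcal{H}\to X$ with $K=xf$ and $\|x\|\|f\|\leq c.$
\end{thm}

Throughout, the letters $x,y$ denote operators defined on a Hilbert space, and $f$ denotes an operator with values in one.

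\subsection{Absolutely $2$-summing operators}\label{summing subsection}

Let $\pi_2$ be the $2$-summing norm. It dominates the operator norm. The following standard facts (see \cite{DJT,Pietsch}) are needed in Section \ref{positive section} only. Here $E$ is a finite dimensional normed space and $V\in\mathcal{L}(E).$
\begin{enumerate}[(P1)]
\item The $l_2$-norm of $\lambda(V)$ is at most $\pi_2(V).$
\item $\pi_2(V)=\sup\{|\Tr(VW)|:\ W\in\mathcal{L}(E),\ \pi_2(W)\leq1\}.$
\item If $E$ is a subspace of $X,$ then $V$ extends to an operator $X\to E$ with the same $2$-summing norm.
\end{enumerate}

\subsection{Matrices}

We give $\{1,\dots,N\}$ the uniform probability measure and denote the corresponding $L_p$-norm on $\mathbb{C}^N$ by $|\cdot|_p.$ Let $H_N=(\mathbb{C}^N,|\cdot|_2)$ and $d_q=N\chi_{\{q\}}.$ Subscripts on an operator norm indicate the norms used in the domain and in the range. For example, $\|V\|_{1\to Y}=\max_q\|Vd_q\|$ for $V:H_N\to Y.$

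We identify $V:H_N\to H_{N'}$ with the matrix $V(p,q)=(Vd_q)(p).$ Its $q$-th column is $Vd_q$ and its $p$-th row is the complex conjugate of $V^*d_p.$ Rows and columns are measured in the norm $|\cdot|_2.$ Then $\|V\|_{1\to2}$ is the largest norm of a column, $\|V\|_{2\to\infty}$ is the largest norm of a row, and $\|V\|_{1\to\infty}$ is the largest modulus of an entry. Moreover, $\|V\|_2^2$ is the mean of $|V(p,q)|^2,$ and for $N=N'$ the trace $\Tr(V)$ is the mean of the diagonal entries. Consequently,
\begin{equation}\label{kernel bounds}
\|V\|_2\leq\|V\|_{1\to2},\qquad\|V\|_2\leq\|V\|_{2\to\infty},\qquad|\Tr(V)|\leq\|V\|_{1\to\infty}.
\end{equation}

\section{Main technical estimates}

This section is finite dimensional in nature. Its goal is Theorem \ref{completion theorem}.

An integer $l\geq4$ is called a level. With $\varepsilon=2^{-l},$ set
$$D_l=\varepsilon^{-4},\quad\delta_l=\varepsilon^8,\quad\sigma_l=\varepsilon^2(1+\varepsilon),\quad a_l=\varepsilon(1+3\varepsilon),\quad U_l=8\varepsilon^{-4}.$$
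We drop the subscript when the level is clear, and use primes for the quantities belonging to a second level $l'.$ Direct computation shows that
\begin{equation}\label{parameters}
U^{-2}=\frac{\delta}{64},\qquad\sigma\leq\frac{a}{8},\qquad\sqrt{\sigma}+2\sigma\leq a\leq\frac12,
\end{equation}
and that
\begin{equation}\label{product}
\prod_{l\geq4}a_l^2\sqrt{D_l}=\prod_{l\geq4}(1+3\cdot2^{-l})^2\leq e^{3/4}<3.
\end{equation}
By \eqref{parameters}, $(a-\sigma)(a'-\sigma')\geq\sqrt{\sigma\sigma'}+\sigma\sigma'.$ Thus any two levels, equal or not, satisfy
\begin{equation}\label{two levels}
\min\{\sigma,\sigma'\}+\sigma a'+\sigma'a\leq aa'.
\end{equation}

The first lemma is a standard property of random subspaces. What matters is that $\sigma_l\sqrt{D_l}$ tends to $1$ quickly.

\begin{lem}\label{embedding} For every level $l$ and every $n\geq1,$ there is a linear isometry $J:H_n\to H_{Dn}$ such that $|\chi_Sv|_2\leq\sigma|v|_2$ for every $v$ in the range of $J$ and every set $S$ of measure at most $\delta.$
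\end{lem}
\begin{proof} Let $N=Dn$ and $m=\lfloor\delta N\rfloor.$ If $m=0,$ any isometry will do, so let $m\geq1.$ Let $G$ be an $N\times n$ matrix of independent standard real Gaussian variables, acting between the usual Euclidean spaces, and let $t>0.$ By Theorem II.13 in \cite{DS}, each of the following events has probability at most $e^{-t^2/2}$: the least singular value of $G$ is below $\sqrt N-\sqrt n-t$; the submatrix formed by $m$ given rows has norm above $\sqrt m+\sqrt n+t.$

Take $t=\varepsilon^3\sqrt N/2.$ The number of events is $1+\binom Nm\leq(2e/\delta)^{\delta N},$ and $\delta\log(2e/\delta)<\varepsilon^6/8$ because $\varepsilon\leq1/16.$ Hence some $G$ avoids all of them. Its range in $\mathbb{C}^N$ has dimension $n.$ For $v$ in this range and $S$ of measure at most $\delta,$
$$|\chi_Sv|_2\leq\frac{\varepsilon^4+\varepsilon^2+\varepsilon^3/2}{1-\varepsilon^2-\varepsilon^3/2}|v|_2\leq\sigma|v|_2.$$
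Let $J$ be any isometry onto this range.
\end{proof}

We fix these isometries once and for all and denote them by $J_l$ or $J.$ The dimension will be clear from the context. The truncation in the next lemma is the one used by Lyubarskii and Vershynin \cite{LV} to produce Kashin representations.

\begin{lem}\label{truncation} Fix a level and a Hilbert space $\mathcal{H}.$
\begin{enumerate}[(a)]
\item\label{trunca} If $M:H_n\to\mathcal{H}$ and $\|M\|_2\leq1,$ then there is $\widetilde M:H_{Dn}\to\mathcal{H}$ with $\|\widetilde M\|_2\leq1$ and $\|MJ^*-a\widetilde M\|_{1\to\mathcal{H}}\leq U.$
\item\label{truncb} If $M:\mathcal{H}\to H_n$ and $\|M\|_2\leq1,$ then there is $\widetilde M:\mathcal{H}\to H_{Dn}$ with $\|\widetilde M\|_2\leq1$ and $\|JM-a\widetilde M\|_{\mathcal{H}\to\infty}\leq U.$
\end{enumerate}
\end{lem}
\begin{proof} In \eqref{trunca}, the mean of $\|MJ^*d_q\|^2$ over $q$ is $\|M\|_2^2\leq1.$ So the set $S=\{q:\|MJ^*d_q\|>U\}$ has measure at most $U^{-2}\leq\delta.$ Put $\widetilde M=a^{-1}MJ^*\chi_S,$ where $\chi_S$ acts by multiplication. Then $\|\widetilde M\|_2\leq a^{-1}\|\chi_SJ\|\leq\sigma/a\leq1,$ and $MJ^*-a\widetilde M=MJ^*\chi_{S^c}$ satisfies the required bound. Part \eqref{truncb} follows by taking adjoints.
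\end{proof}

We need to perform these two operations simultaneously, when the outcome of each one separately has been prescribed.

\begin{thm}\label{completion theorem} Let $l,l'$ be levels, with isometries $J:H_n\to H_N$ and $J':H_{n'}\to H_{N'}.$ Suppose that the operators
$$M_{00}:H_n\to H_{n'},\qquad M_{10}:H_N\to H_{n'},\qquad M_{01}:H_n\to H_{N'}$$
have Hilbert-Schmidt norms at most $1$ and satisfy
$$\|M_{00}J^*-aM_{10}\|_{1\to2}\leq U,\qquad\|J'M_{00}-a'M_{01}\|_{2\to\infty}\leq U'.$$
Then there is $M_{11}:H_N\to H_{N'}$ with $\|M_{11}\|_2\leq1$ such that
\begin{gather}
\|M_{01}J^*-aM_{11}\|_{1\to2}\leq U,\label{comp1}\\
\|J'M_{10}-a'M_{11}\|_{2\to\infty}\leq U',\label{comp2}\\
\|J'M_{00}J^*-aJ'M_{10}-a'M_{01}J^*+aa'M_{11}\|_{1\to\infty}\leq UU'.\label{comp3}
\end{gather}
\end{thm}
\begin{proof} Consider the $N'\times N$ matrices
$$M=J'M_{00}J^*,\qquad E=aJ'M_{10},\qquad F=a'M_{01}J^*.$$
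Their Hilbert-Schmidt norms are at most $1,$ $a$ and $a'$ respectively. The columns of $M$ and $E$ lie in the range of $J'.$ The conjugates of the rows of $M$ and $F$ lie in the range of $J.$ The columns of $M-E$ have norm at most $U,$ and the rows of $M-F$ have norm at most $U'.$

Call a column bad if $F$ has norm greater than $a'U/4$ in that column, or $E$ has norm greater than $U$ there. Call a row bad if $E$ has norm greater than $aU'/4$ in that row, or $F$ has norm greater than $U'$ there. By Chebyshev's inequality, the proportion of bad columns is at most $17/U^2$ and that of bad rows is at most $17/U'^2.$ Let $\mathcal{C}$ and $\mathcal{R}$ be the sets of matrix positions lying in bad columns and in bad rows, respectively. In this proof, characteristic functions multiply matrices entrywise. Set
$$W=M-E\chi_{\mathcal{R}^c}-F\chi_{\mathcal{C}^c},\qquad\mathcal{S}=(\mathcal{C}\cap\mathcal{R})\cup\{|W|>UU'\}.$$

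Outside $\mathcal{R},$ the matrix $W$ coincides with $(M-E)-F\chi_{\mathcal{C}^c},$ whose columns have norm at most $2U.$ Therefore $\mathcal{R}\cup\mathcal{S}$ meets every column in a set of measure at most $(17+4)/U'^2\leq\delta'.$ Symmetrically, $\mathcal{C}\cup\mathcal{S}$ meets every row in a set of measure at most $\delta.$ Define
$$G=E\chi_{\mathcal{R}\cup\mathcal{S}}+F\chi_{\mathcal{C}\cup\mathcal{S}}-M\chi_{\mathcal{S}},\qquad M_{11}=\frac{G}{aa'}.$$
Apply Lemma \ref{embedding} to the columns of $E,$ to the rows of $F,$ and to either the rows or the columns of $M.$ Together with \eqref{two levels}, this gives
$$\|G\|_2\leq\sigma'a+\sigma a'+\min\{\sigma,\sigma'\}\leq aa'.$$
So $\|M_{11}\|_2\leq1.$ Next, $M-E-F+G=W\chi_{\mathcal{S}^c},$ which proves \eqref{comp3}.

Finally,
$$a'(M_{01}J^*-aM_{11})=F-G=F\chi_{(\mathcal{C}\cup\mathcal{S})^c}+(M-E)\chi_{\mathcal{S}}-E\chi_{\mathcal{R}\setminus\mathcal{S}}.$$
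By Lemma \ref{embedding}, every column of the middle term has norm at most $\sigma'U.$ In a bad column the other two terms vanish, since $\mathcal{C}\cap\mathcal{R}\subset\mathcal{S}.$ In any other column the first term has norm at most $a'U/4,$ and the last has norm at most $\sigma'U$ by Lemma \ref{embedding}. As $a'/4+2\sigma'\leq a',$ we obtain \eqref{comp1}. Interchanging rows with columns, $E$ with $F$ and $l$ with $l'$ gives \eqref{comp2}.
\end{proof}

\section{A space whose compact operators factor through Hilbert space}

Here we construct the space used in Theorem \ref{main theorem}. Fix a sequence $\rho$ as in that theorem and put
$$\psi(n)=\sum_{k=0}^n\rho(k)^2,\quad n\geq0.$$

\begin{thm}\label{space theorem} There exist a separable Banach space $X,$ contractions $A:X\to H$ and $B:H\to X,$ and a constant $c$ with the following properties.
\begin{enumerate}[(a)]
\item\label{spa} $AB=\rho.$
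\item\label{spb} For all bounded operators $x:H\to X$ and $f:X\to H,$
$$\|fx\|_{(n)}\leq c\|f\|\|x\|\psi(n)^{1/2},\quad n\geq0.$$
\item\label{spc} Every compact operator on $X$ can be written as $xf,$ where $x:H\to X$ and $f:X\to H$ are norm limits of finite rank operators.
\end{enumerate}
\end{thm}

\subsection{The construction}

Let $\kappa=2U_4.$ We define normed spaces $X_0\subset X_1\subset\cdots$ with isometric inclusions, a contraction $A$ from their union to $H,$ and contractions $y_i:H_{N_i}\to X_i,$ $i\geq1,$ with $\|Ay_i\|_2\leq1.$ We start with $X_0=H$ and $A=\rho$ on $X_0.$

The $i$-th step is specified by a level $l$ and an operator $x_i:H_n\to X_{i-1}$ of one of two types:
\begin{enumerate}[(I)]
\item $x_i=y_j$ for some $1\leq j<i$;
\item $\kappa\|x_i\|\leq1$ and $\|Ax_i\|_2\leq1.$
\end{enumerate}
In both cases $\|x_i\|\leq1$ and $\|Ax_i\|_2\leq1.$ Put $N_i=Dn.$ Let $X_i=X_{i-1}\oplus H_{N_i}$ as a vector space and let $y_i$ be the inclusion of the second summand. For $z\in X_i,$ set
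$$\|z\|=\inf\big\{\|z'\|_{X_{i-1}}+|h|_2+U|g|_1:\ z=z'+y_ih+(x_iJ^*-ay_i)g\big\},$$
where $z'\in X_{i-1}$ and $g,h\in H_{N_i}.$ With respect to this seminorm,
\begin{equation}\label{step bounds}
\|y_i\|\leq1,\qquad\|x_iJ^*-ay_i\|_{1\to X_i}\leq U.
\end{equation}
Moreover, a linear map $V$ from $X_i$ to a normed space $Y$ has norm at most $r$ provided that
\begin{equation}\label{universal}
\|V\|_{X_{i-1}\to Y}\leq r,\qquad\|Vy_i\|\leq r,\qquad\|V(x_iJ^*-ay_i)\|_{1\to Y}\leq rU.
\end{equation}

Let $f$ be a contraction from $X_{i-1}$ to a Hilbert space such that $\|fx_i\|_2\leq1.$ Apply Lemma \ref{truncation} \eqref{trunca} to $M=fx_i$ and set $fy_i=\widetilde M.$ By \eqref{universal}, this extends $f$ to a contraction on $X_i$ with $\|fy_i\|_2\leq1.$ We extend $A$ in this way. The same procedure applies to every linear functional of norm at most $1,$ so the inclusion $X_{i-1}\subset X_i$ is isometric. The projection onto the second summand is bounded by \eqref{universal}, so an element of seminorm $0$ lies in $X_{i-1}$ and hence is $0.$ Thus $X_i$ is a separable normed space, and the step is complete.

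It remains to say which steps are taken. As soon as $X_j$ is defined, we add countably many pairs to a waiting list. If $j\geq1,$ we add $(y_j,l)$ for all levels $l.$ For every $n$ we also choose a countable dense subset of the set of operators $H_n\to X_j$ of type (II), and add $(x,l)$ for all $x$ in this subset and all levels $l.$ These pairs remain of type (I) or (II) at all later stages. By a diagonal enumeration, we arrange that every listed pair is used at some step.

Let $X$ be the completion of $\bigcup_iX_i,$ extend $A$ by continuity, and let $B:H\to X$ be the inclusion of $X_0.$ Then $AB=\rho.$ For $x:H_n\to X$ and $f:X\to H_n,$ define
$$\alpha(x)=\max\{\kappa\|x\|,\|Ax\|_2\},\qquad\beta(f)=\max\{\kappa\|f\|,\|fB\|_2\}.$$
For fixed $n,$ the norm $\alpha$ is equivalent to the operator norm. Hence the listed operators of type (II) are dense in the unit ball of $\alpha.$

\begin{lem}\label{alpha lemma} For all $f:X\to H_m,$ $x:H_n\to X$ and $j\geq1,$
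$$\|fy_j\|_2\leq\kappa\|f\|,\qquad\|fx\|_2\leq\kappa\|f\|\alpha(x).$$
\end{lem}
\begin{proof} The number $s=\sup_j\|fy_j\|_2$ is at most $\sqrt m\|f\|.$ If the $i$-th step has level $4,$ then \eqref{kernel bounds} and \eqref{step bounds} give
$$\|fx_i\|_2=\|fx_iJ^*\|_2\leq\|f(x_iJ^*-ay_i)\|_{1\to2}+a\|fy_i\|_2\leq U_4\|f\|+\frac s2.$$
Every $y_j$ occurs as such an $x_i,$ so $s\leq\kappa\|f\|.$ The right hand side is therefore at most $\kappa\|f\|,$ and the second assertion follows by density.
\end{proof}

\subsection{Trees}

The construction provides the relations \eqref{step bounds} for operators into $X.$ We now show that operators defined on $X$ satisfy the dual relations. A word is a finite, possibly empty, sequence of levels. We write $tl$ for the word $t$ followed by the level $l.$

\begin{defi} A tree on a normed space $Y$ is a family of contractions $f_t:Y\to H_{n(t)},$ indexed by all words $t,$ such that $n(tl)=D_ln(t)$ and
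\begin{equation}\label{tree bound}
\|J_lf_t-a_lf_{tl}\|_{Y\to\infty}\leq U_l
\end{equation}
for every word $t$ and every level $l.$ The operator $f_{\emptyset}$ is called the root.
\end{defi}

\begin{lem}\label{tree lemma} If $\{f_t\}$ is a tree on $Y$ and $x:H_m\to Y,$ then $\|f_tx\|_2\leq\kappa\|x\|$ for all $t.$
\end{lem}
\begin{proof} The number $s=\sup_t\|f_tx\|_2$ is at most $\sqrt m\|x\|.$ From \eqref{kernel bounds} and \eqref{tree bound} with $l=4,$ we get $\|f_tx\|_2=\|J_4f_tx\|_2\leq U_4\|x\|+s/2.$ Hence $s\leq\kappa\|x\|.$
\end{proof}

\begin{prop}\label{tree prop} Every $f:X\to H_n$ with $\beta(f)\leq1$ is the root of a tree on $X$ such that $\|f_tB\|_2\leq1$ for all $t.$
\end{prop}
\begin{proof} On $X_0,$ such a tree is obtained from $fB$ by repeated use of Lemma \ref{truncation} \eqref{truncb}. Suppose that it has been extended to a tree on $X_{i-1},$ with root $f|_{X_{i-1}},$ such that $\|f_ty_j\|_2\leq1$ for all $t$ and all $1\leq j<i.$ Then
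$$\|f_tx_i\|_2\leq1\quad\mbox{for all }t.$$
Indeed, for type (I) this is part of the hypothesis, and for type (II) it follows from Lemma \ref{tree lemma}.

Let $J,a,U$ belong to the level of the $i$-th step. To extend $f_t$ to $X_i$ means to choose $f_ty_i.$ We do so by induction on the length of $t,$ in such a way that
\begin{equation}\label{tree induction}
\|f_ty_i\|_2\leq1,\qquad\|f_t(x_iJ^*-ay_i)\|_{1\to2}\leq U.
\end{equation}
For the empty word we take the given operator $fy_i.$ It satisfies \eqref{tree induction} by Lemma \ref{alpha lemma} and \eqref{step bounds}, since $\kappa\|f\|\leq1.$

Suppose that $f_ty_i$ has been chosen, and let $l'$ be a level. The operators
$$M_{00}=f_tx_i,\qquad M_{10}=f_ty_i,\qquad M_{01}=f_{tl'}x_i$$
satisfy the assumptions of Theorem \ref{completion theorem}, by \eqref{tree induction} and by \eqref{tree bound} on $X_{i-1}.$ Put $f_{tl'}y_i=M_{11}.$ The bound $\|M_{11}\|_2\leq1$ and \eqref{comp1} give \eqref{tree induction} for the word $tl'.$ For $V=J'f_t-a'f_{tl'},$ the inequalities \eqref{comp2} and \eqref{comp3} read
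$$\|Vy_i\|_{2\to\infty}\leq U',\qquad\|V(x_iJ^*-ay_i)\|_{1\to\infty}\leq UU'.$$
By \eqref{universal}, $\|V\|_{X_i\to\infty}\leq U'.$ Also, \eqref{universal} and \eqref{tree induction} show that every $f_t$ is a contraction on $X_i.$ We have thus extended the tree to $X_i$ and kept the inductive hypothesis. Passing to the union and to the completion proves the assertion.
\end{proof}

Combining Proposition \ref{tree prop} with Lemma \ref{tree lemma}, we find that
\begin{equation}\label{beta bound}
\|fx\|_2\leq\kappa\beta(f)\|x\|,\qquad f:X\to H_n,\quad x:H_m\to X.
\end{equation}

\subsection{Compact operators}

For an arbitrary bounded operator $K,$ these estimates bound the trace of the $n\times n$ matrix $fKx$ by a multiple of $\sqrt n.$ Compactness improves this to $o(\sqrt n).$ Because the product \eqref{product} converges, this small gain leads to a bound independent of $n.$

\begin{prop}\label{trace prop} There is a constant $c_1$ such that
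$$|\Tr(fKx)|\leq c_1\|K\|\beta(f)\alpha(x)$$
for every compact $K\in\mathcal{L}(X),$ every $n\geq1$ and all $x:H_n\to X,$ $f:X\to H_n.$
\end{prop}
\begin{proof} Assume that $\|K\|\leq1$ and set
$$\theta(n)=n^{-1/2}\sup\{|\Tr(fKx)|:\ \alpha(x)\leq1,\ \beta(f)\leq1\},\qquad\Theta(n)=\sup_{m\geq n}\theta(m),$$
where $x:H_n\to X$ and $f:X\to H_n.$ For such $x$ and $f,$ \eqref{beta bound} gives $\|fKx\|_2\leq1.$ Hence $\Theta(n)\leq1.$

We claim that $\theta(n)\to0.$ Let $\eta>0.$ Since $K$ is compact, there is a subspace $Y\subset X$ of finite codimension $r$ with $\|K|_Y\|\leq\eta.$ Let $p$ be the orthogonal projection of $H_n$ onto $x^{-1}(Y).$ Then $1-p$ has rank at most $r,$ and $\|fKxp\|_2\leq\kappa\|Kxp\|\leq\eta$ by \eqref{beta bound}. Thus $|\Tr(fKx)|\leq\eta\sqrt n+r,$ and the claim follows.

Fix a level $k$ so large that $6\kappa^2\sum_{l\geq k}a_l\leq1/2.$ Let $x:H_n\to X$ be a listed operator of type (II), and let $f:X\to H_n$ satisfy $\beta(f)\leq1.$ Put $n_j=nD_k\cdots D_{k+j-1}$ (so $n_0=n$) and define
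$$x^{(j)}:H_{n_j}\to X,\qquad f^{(j)}:X\to H_{n_j},\qquad j\geq0,$$
as follows. We set $x^{(0)}=x,$ and $x^{(j+1)}=y_i$ where $i$ is a step which uses the pair $(x^{(j)},k+j).$ We let $f^{(j)}$ be the member of the tree from Proposition \ref{tree prop} indexed by the word $(k,\dots,k+j-1).$ Then $\alpha(x^{(j)})\leq\kappa$ and $\beta(f^{(j)})\leq\kappa.$ In particular,
$$\tau_j=n_j^{-1/2}|\Tr(f^{(j)}Kx^{(j)})|\leq\kappa^2\theta(n_j)\to0\quad\mbox{as }j\to\infty.$$

Let $J,a,U,D$ belong to the level $k+j.$ By \eqref{kernel bounds}, \eqref{step bounds} and \eqref{tree bound}, the trace of
$$(Jf^{(j)}-af^{(j+1)})K(x^{(j)}J^*-ax^{(j+1)})$$
has modulus at most $U^2.$ This trace equals
\begin{multline*}
\Tr(f^{(j)}Kx^{(j)})-a\Tr(f^{(j)}Kx^{(j+1)}J)\\
-a\Tr(J^*f^{(j+1)}Kx^{(j)})+a^2\Tr(f^{(j+1)}Kx^{(j+1)}).
\end{multline*}
The two middle traces are taken on the smaller space $H_{n_j}.$ Since $\alpha(x^{(j+1)}J)\leq\kappa$ and $\beta(J^*f^{(j+1)})\leq\kappa,$ each has modulus at most $\kappa^2\sqrt{n_j}\,\Theta(n).$ Dividing by $\sqrt{n_j},$ we obtain
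$$\tau_j\leq\frac{U^2}{\sqrt{n_j}}+2a\kappa^2\Theta(n)+a^2\sqrt D\,\tau_{j+1}.$$
We iterate this inequality, using \eqref{product} and $\tau_j\to0.$ By the choice of $k,$ the result is
$$\tau_0\leq\frac{c_0}{\sqrt n}+\frac12\Theta(n),\qquad c_0=3\sum_{j\geq0}\frac{U_{k+j}^2}{\sqrt{D_k\cdots D_{k+j-1}}}.$$
The series converges, since the ratio of consecutive terms is $256\cdot4^{-k-j}.$

By density, $\theta(n)\leq c_0n^{-1/2}+\Theta(n)/2$ for every $n.$ The right hand side is non-increasing in $n,$ so it also bounds $\Theta(n).$ As $\Theta(n)$ is finite, we conclude that $\Theta(n)\leq2c_0n^{-1/2}.$ This is the assertion, with $c_1=2c_0.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{space theorem}] Property \eqref{spa} holds by construction.

To prove \eqref{spb}, let $x:H\to X$ and $f:X\to H$ be contractions, and let $p,q$ be orthogonal projections of rank at most $n+1.$ Let $q'$ be the orthogonal projection onto the range of $Axp.$ Its rank is at most $n+1,$ so $\|q'AB\|_2\leq\psi(n)^{1/2}.$ We identify the ranges of these projections with spaces $H_m.$ By \eqref{beta bound},
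$$\|Axp\|_2=\|q'Axp\|_2\leq\kappa\beta(q'A)\leq\kappa\max\{\kappa,\psi(n)^{1/2}\}.$$
Lemma \ref{alpha lemma} now gives
$$\|qfxp\|_2\leq\kappa\alpha(xp)\leq\kappa^2\max\{\kappa,\psi(n)^{1/2}\}.$$
Since $\psi(n)\geq\rho(0)^2,$ we obtain \eqref{spb} with $c=\kappa^3/\rho(0).$

We turn to \eqref{spc}. Let $K\in\mathcal{L}(X)$ be compact and let $(u_{ij})$ be an $n\times n$ unitary matrix. Take $z_j\in X$ and $\phi_i\in X^*$ with $\sum_j\|z_j\|^2\leq1$ and $\sum_i\|\phi_i\|^2\leq1.$ For an orthonormal basis $\{e_i\}$ of $H_n,$ put
$$xe_i=\sum_ju_{ij}z_j,\qquad fz=\sum_i\phi_i(z)e_i.$$
The numbers $\|x\|,$ $\|Ax\|_2,$ $\|f\|$ and $\|fB\|_2$ are all at most $1.$ By Proposition \ref{trace prop},
$$\Big|\sum_i\phi_i\Big(\sum_ju_{ij}Kz_j\Big)\Big|=|\Tr(fKx)|\leq c_1\kappa^2\|K\|.$$
Taking the supremum over $\{\phi_i\}$ and applying Theorem \ref{lp criterion}, we get a factorization through a Hilbert space,
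\begin{equation}\label{factorization}
K=xf,\qquad\|x\|\|f\|\leq c_1\kappa^2\|K\|.
\end{equation}
Since $X$ is separable, this Hilbert space may be taken to be $H.$

It follows that $K$ is a norm limit of finite rank operators, by an argument which goes back to Kalton \cite{Kalton1974} and John \cite{John}. Let $p_m$ be finite rank orthogonal projections increasing to the identity of $H,$ and let $K_m=xp_mf.$ For $\xi\in X^{**}$ and $\phi\in X^*,$ we have
$$\xi(K_m^*\phi)=\phi(xp_mf^{**}\xi)\to\phi(xf^{**}\xi)=\xi(K^*\phi).$$
Sending $L$ to the function $(\xi,\phi)\mapsto\xi(L^*\phi)$ embeds the compact operators isometrically into the continuous functions on the product of the weak$^*$ compact unit balls of $X^{**}$ and $X^*.$ By the dominated convergence theorem, $K_m\to K$ weakly. By Mazur's theorem, suitable convex combinations of the $K_m$ converge to $K$ in norm.

We can therefore write $K=\sum_jF_j$ with $F_j$ of finite rank and $\sum_j\|F_j\|^{1/2}<\infty.$ Apply \eqref{factorization} to $F_j.$ Replace the Hilbert space by the closed range of the right factor, and then by the orthogonal complement in it of the kernel of the left factor. After rescaling, we obtain a factorization $F_j=v_jw_j$ through a finite dimensional Hilbert space, with $\|v_j\|,\|w_j\|\leq\kappa(c_1\|F_j\|)^{1/2}.$ Place these spaces in $H$ as mutually orthogonal subspaces, and extend each $v_j$ by zero. The series $\sum_jv_j$ and $\sum_jw_j$ converge in norm, and their product is $K.$
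\end{proof}

\section{West decomposition vs spectral traces}

We now deduce Theorem \ref{main theorem}. Recall that $\psi(n)\to\infty$ and $(n+1)\rho(n)^2\leq1.$ Let $\mathcal{I}_\psi$ be the set of all $R\in\mathcal{L}(H)$ such that
$$\sum_{k=0}^n\mu(k,R)=O(\psi(n)),\qquad(n+1)\mu(n,R)=o(\psi(n)).$$
Since $\psi$ increases and $\psi(n)=o(n),$ this is an ideal of compact operators. On it, Dixmier's construction \cite{Dixmier} works with an arbitrary free ultrafilter.

\begin{lem}\label{dixmier lemma} Let $\omega$ be a free ultrafilter on the non-negative integers. The formula
$$\varphi_\omega(R)=\lim_{n\to\omega}\frac1{\psi(n)}\sum_{k=0}^n\lambda(k,R)$$
defines a linear functional on $\mathcal{I}_\psi.$
\end{lem}
\begin{proof} First, $\mathcal{I}_\psi$ is closed with respect to the logarithmic submajorization. Indeed, let $R'\prec\prec_{\log}R\in\mathcal{I}_\psi.$ Then $R'$ inherits the first defining condition. Write $\mu(k,R)=\eta_k\psi(k)/(k+1)$ with $\eta_k\to0.$ Since $(n+1)!\geq((n+1)/e)^{n+1},$
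$$\mu(n,R')\leq\Big(\prod_{k=0}^n\mu(k,R)\Big)^{\frac1{n+1}}\leq\frac{e\psi(n)}{n+1}\Big(\prod_{k=0}^n\eta_k\Big)^{\frac1{n+1}},$$
and the second condition follows.

For positive $R\in\mathcal{I}_\psi,$ set $\varphi(R)=\lim_{n\to\omega}\psi(n)^{-1}\sum_{k=0}^n\mu(k,R).$ For positive $R_1,R_2\in\mathcal{I}_\psi,$ the Ky Fan inequalities give
$$\sum_{k=0}^n\mu(k,R_1+R_2)\leq\sum_{k=0}^n\big(\mu(k,R_1)+\mu(k,R_2)\big)\leq\sum_{k=0}^{2n+1}\mu(k,R_1+R_2).$$
The outer sums differ by at most $(n+1)\mu(n,R_1+R_2)=o(\psi(n)).$ So $\varphi$ is additive, and it extends to a trace on $\mathcal{I}_\psi.$ By Theorem \ref{sz theorem}, $\varphi(R)=\varphi(\lambda(R))$ for every $R\in\mathcal{I}_\psi.$

Let $v$ be the positive or negative part of the real or imaginary part of $\lambda(R).$ As $0\leq v\leq|\lambda(R)|$ and $\lambda(R)\in\mathcal{I}_\psi,$
$$0\leq\sum_{k=0}^n\mu(k,v)-\sum_{k=0}^nv(k)\leq(n+1)|\lambda(n,R)|=o(\psi(n)).$$
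Combining the four parts gives $\varphi(\lambda(R))=\varphi_\omega(R).$ Hence $\varphi_\omega=\varphi$ is linear.
\end{proof}

\begin{prop}\label{perturbation prop} Let $S=P+S_0\in\mathcal{L}(H),$ where $P\geq0,$ $\mu(P)=\rho$ and $\|S_0\|_{(n)}=o(\psi(n)^{1/2}).$ Then $S$ is compact and
$$\lim_{n\to\infty}\frac1{\psi(n)}\sum_{k=0}^n\lambda(k,S)^2=1.$$
\end{prop}
\begin{proof} Compactness follows from $\mu(n,S_0)^2\leq\|S_0\|_{(n)}^2/(n+1)\to0.$ Write $S^2=P^2+R,$ where $R=PS_0+S_0P+S_0^2.$ By \eqref{horn}, $\sum_{k=0}^n\mu(k,R)=o(\psi(n)).$ Thus $R\in\mathcal{I}_\psi,$ and Weyl's inequality gives $\varphi_\omega(R)=0.$ Also, $P^2\in\mathcal{I}_\psi$ and $\varphi_\omega(P^2)=1.$ By Lemma \ref{dixmier lemma}, $\varphi_\omega(S^2)=1$ for every free ultrafilter $\omega.$ Since $\lambda(S)^2$ is an eigenvalue sequence of $S^2,$ the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}] Take $X,A,B$ from Theorem \ref{space theorem} and set $T=BA.$ The operator $T^2=B\rho A$ is compact, and $\lambda(T)=\lambda(AB)=\rho$ by \eqref{related}. This proves \eqref{maina}.

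Let $K\in\mathcal{L}(X)$ be compact, and write $K=xf$ as in Theorem \ref{space theorem} \eqref{spc}. Then
$$T+K=\begin{pmatrix}B&x\end{pmatrix}\begin{pmatrix}A\\f\end{pmatrix}.$$
The product in the opposite order is the operator
$$S=\begin{pmatrix}\rho&0\\0&0\end{pmatrix}+\begin{pmatrix}0&Ax\\fB&fx\end{pmatrix}=P+S_0$$
on $H\oplus H\cong H.$ For every finite rank operator $x':H\to X,$ Theorem \ref{space theorem} \eqref{spb} gives
$$\|Ax\|_{(n)}\leq\|Ax'\|_2+c\|x-x'\|\psi(n)^{1/2}.$$
Since $\psi(n)\to\infty$ and $\|x-x'\|$ can be made arbitrarily small, we have $\|Ax\|_{(n)}=o(\psi(n)^{1/2}).$ The same argument applies to $fx$ and, after approximating $f,$ to $fB.$ Hence $S$ satisfies the assumptions of Proposition \ref{perturbation prop}. By \eqref{related}, $\lambda(T+K)=\lambda(S),$ and \eqref{mainb} follows.

Since $\psi$ is unbounded, \eqref{mainb} forces $T+K$ to have infinitely many non-zero eigenvalues. In particular, $T+K$ is not quasi-nilpotent.
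\end{proof}

\section{Riesz operators with square summable eigenvalues}\label{positive section}

It remains to prove Theorem \ref{threshold theorem}. On a Hilbert space, the compact part of a West decomposition is the diagonal of a triangular form of $T.$ The next lemma supplies a substitute for this diagonal in an arbitrary norm.

\begin{lem}\label{triangular lemma} Let $e_0,\dots,e_{n-1}$ be a basis of a normed space $E,$ and let $\zeta_0,\dots,\zeta_{n-1}\in\mathbb{C}.$ There is an operator $V\in\mathcal{L}(E),$ upper triangular in this basis and with diagonal $\{\zeta_k\},$ such that $\pi_2(V)\leq(\sum_k|\zeta_k|^2)^{1/2}.$
\end{lem}
\begin{proof} Let $V_0$ be the diagonal operator with entries $\zeta_k.$ Let $d$ be its $\pi_2$-distance from the subspace of strictly upper triangular operators. By the Hahn-Banach theorem and (P2), there is $W\in\mathcal{L}(E)$ such that $\pi_2(W)\leq1,$ $\Tr(WV_0)=d,$ and $\Tr(WN)=0$ for all strictly upper triangular $N.$ The last condition means that $W$ is upper triangular. Its diagonal entries $w_k$ are therefore its eigenvalues, and $\sum_k|w_k|^2\leq1$ by (P1). Hence
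$$d=\sum_kw_k\zeta_k\leq\Big(\sum_k|\zeta_k|^2\Big)^{1/2}.$$
The distance is attained because $\mathcal{L}(E)$ is finite dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold theorem}] We begin with \eqref{thra}. Let $T$ be a Riesz operator on a Banach space $Y$ with $\lambda(T)\in l_2.$ If $T$ has finitely many non-zero eigenvalues and $\Pi$ is the corresponding spectral projection, then $T=T\Pi+T(1-\Pi)$ is a West decomposition.

Otherwise, we put $T$ in triangular form on the spectral subspace of each non-zero eigenvalue and concatenate the bases. This gives linearly independent vectors $e_0,e_1,\dots$ and a sequence $\zeta\in l_2$ such that
$$(T-\zeta_n)e_n\in E_n={\rm span}\{e_k:k<n\},\quad n\geq0.$$
The closed linear span $E$ of these vectors contains the spectral subspace of every non-zero eigenvalue.

Choose $0=n_0<n_1<\cdots$ such that the $l_2$-norms $r_j$ of the sequences $\zeta\chi_{[n_j,n_{j+1})}$ are summable. Lemma \ref{triangular lemma} provides an upper triangular operator on $E_{n_{j+1}}$ with diagonal $\zeta\chi_{[n_j,n_{j+1})}$ and with $2$-summing norm at most $r_j.$ By (P3), it extends to an operator $K_j:Y\to E_{n_{j+1}}$ with $\|K_j\|\leq r_j.$ Note that $K_je_n\in E_n$ for $n\geq n_{j+1}.$ Hence $K=\sum_jK_j$ is compact, its range lies in $E,$ and $(K-\zeta_n)e_n\in E_n$ for all $n.$ The Riesz operator $Q=T-K$ is thus nilpotent on every $E_n.$

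Suppose that $\nu\neq0$ lies in the spectrum of $Q.$ Since $Q-\nu$ is Fredholm of index $0,$ there is $0\neq\phi\in Y^*$ with $Q^*\phi=\nu\phi.$ Nilpotency of $Q$ on each $E_n$ implies that $\phi$ vanishes on $E.$ So $K^*\phi=0$ and $T^*\phi=\nu\phi.$ Now $\phi$ vanishes both on the range of $T-\nu$ and on the spectral subspace of $T$ at $\nu.$ These two subspaces span $Y,$ a contradiction. Therefore $Q$ is quasi-nilpotent, which proves \eqref{thra}.

For \eqref{thrb}, the ideal $\mathcal{I}$ contains a positive non-increasing sequence $z\notin l_2.$ Put $\rho(n)=\min\{z(n),(n+1)^{-1/2}\}.$ Then $\rho\in\mathcal{I}.$ By the Cauchy condensation test, $\sum_j2^jz(2^j-1)^2=\infty,$ and so
$$\sum_{j\geq0}2^j\rho(2^j-1)^2=\sum_{j\geq0}\min\{2^jz(2^j-1)^2,1\}=\infty.$$
The same test shows that $\rho\notin l_2.$ Theorem \ref{main theorem} now gives the required operator.
\end{proof}

\end{document}
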